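\documentclass[12pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\G}{\mathcal{G}}
\newcommand{\HG}{\mathcal{H}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\Boot}{\mathcal{N}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Groupoids with amenable orbits]{The $K$-theory of \'etale groupoids with amenable orbits.}
\author{Claude}
\date{Autonomous unpublished manuscript}

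\begin{abstract}
Let $\G$ be an \'etale groupoid, possibly non-Hausdorff, with finite-dimensional unit space, amenable orbits and arbitrary isotropy groups. We prove that a homology theory vanishes on a crossed product by $\G$, or on all of its quotients, as soon as it does so over each isotropy group. Hence $\G$ satisfies the Baum--Connes conjecture with coefficients if its isotropy groups do and $\G$ is Hausdorff and amenable at infinity. An analogue for full crossed products needs neither of the last two assumptions. We also deduce that every ideal and every quotient of $C^*(\G)$, the essential algebra included, satisfies the UCT when $\G$ is amenable with locally virtually polycyclic isotropy groups.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{OP}, Ortega and Pardo described the $C^*$-algebra of a finitely aligned left cancellative small category by a tight groupoid. They used this model to study simplicity, and to prove amenability for a class of Zappa--Sz\'ep products. To go on and classify such algebras, one needs the Universal Coefficient Theorem (UCT) and control of $K$-theory. For amenable Hausdorff groupoids, both come from Tu's extension \cite{Tu} of the Higson--Kasparov theorem \cite{HK}. The groupoids of small categories leave this setting in two ways, both due to isotropy. First, the isotropy groups need not be amenable, even when the orbits grow slowly. Second, for a non-Hausdorff groupoid the simple algebra is in general the essential algebra \cite{KM}. This is a quotient of the groupoid algebra, and the UCT is not known to pass to quotients.

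In \cite{BP}, B\"onicke and Proietti deduced the Baum--Connes conjecture for a bundle of groups from the conjecture for its fibres, under an exactness hypothesis. There every orbit is a point. Guentner, Willett and Yu \cite{GWY} and Oyono-Oyono \cite{Oy} proved the conjecture for groupoids that can be cut into simple pieces by Mayer--Vietoris arguments. As for quotients, Eckhardt and Gillaspy \cite{EG} proved the UCT for irreducible representations of finitely generated nilpotent groups. For recent work on singular ideals and on assembly maps for essential algebras, see \cite{Hu,Ma}.

Here we show that if the orbits are amenable, then the isotropy groups are the only obstruction in both problems. Let $\G$ be a second countable \'etale groupoid with finite-dimensional unit space and amenable orbits (Definition \ref{def:orbits}). Our main result, Theorem \ref{thm:main}, reduces the vanishing of a homology theory on a crossed product by $\G$, or on its quotients, to the same question over one unit at a time. It has two consequences.
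\begin{enumerate}
\item If $\G$ is Hausdorff and amenable at infinity, and its isotropy groups satisfy the Baum--Connes conjecture with coefficients, then so does $\G$. For full crossed products, the going-down form of the conjecture holds for $\G$ if and only if it holds for its isotropy groups, with no separation or exactness hypothesis (Theorem \ref{thm:BC}).
\item If $\G$ is amenable and its isotropy groups are locally virtually polycyclic, then all ideals and quotients of $C^*(\G)$ satisfy the UCT (Theorem \ref{thm:UCT}). For the essential algebra, the hypothesis is only needed on the kernel of a cocycle into an amenable group (Theorem \ref{thm:ess}). In particular, the essential algebra of every contracting self-similar group is a UCT Kirchberg algebra.
\end{enumerate}
We do not settle the UCT for essential algebras with arbitrary amenable isotropy; see Remark \ref{rem:open}.

The proof multiplies a class by a Bott element whose centre varies slowly along the orbits. The idea that such elements obey estimates independent of the dimension is due to Higson and Kasparov \cite{HK} and Yu \cite{Yu}. In our argument the groupoid acts trivially on the Euclidean space, which makes the construction compatible with every ideal. The centres come from finer and finer colourings of the unit space with a fixed number of colours. In the limit, the Bott element lives on a subgroupoid with finite orbits.

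The paper is organized as follows. Section 1 fixes the background. Section 2 introduces amenable orbits and builds the colourings. Section 3 treats subgroupoids with finite orbits, and Section 4 proves the main theorem. Sections 5 and 6 deal with the Baum--Connes conjecture and the UCT. In Section 7 we return to Zappa--Sz\'ep products.

\section{Basic facts.}

\subsection{Groupoids and crossed products}
Throughout, $\G$ is a second countable \'etale groupoid, not necessarily Hausdorff. Its unit space $X$ is locally compact, Hausdorff and of finite covering dimension $m$. We fix a metric on $X$, and write $\G^x=r^{-1}(x)$ and $\Gamma_x=\G^x_x$. Compact subsets of $\G$ need not be Hausdorff. Spaces on which groups or groupoids act are second countable, locally compact and Hausdorff, and the anchor map of a $\G$-space is denoted by $\pi$. Groups are countable.

A \emph{$\G$-algebra} is a separable $C_0(X)$-algebra $A$, with fibres $A_x$, on which $\G$ acts. The full and reduced crossed products are completions of the span of the compactly supported sections over open bisections. In both, the norm of such a section is its supremum norm. The full crossed product is universal for families of linear maps on these spaces of sections that respect products, adjoints and inclusions of bisections.

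Let $\HG$ be an open subgroupoid of $\G\ltimes W$, for a $\G$-space $W$, or the restriction of such a subgroupoid to a locally closed invariant set. We write $A\rtimes\HG$ for the crossed product of the pull-back of $A$. We need two standard facts.
\begin{enumerate}
\item[(C1)] For $V\subseteq\HG^{(0)}$ open and invariant, $A\rtimes\HG|_V$ is an ideal of $A\rtimes\HG$, and the quotient is the crossed product over the complement of $V$.
\item[(C2)] For $O\subseteq\HG^{(0)}$ open, $A\rtimes\HG|_O$ is Morita equivalent to $A\rtimes\HG|_{\HG O}$.
\end{enumerate}
They hold for full crossed products \cite{MW}. They hold for reduced ones if $\G$ is Hausdorff and \emph{amenable at infinity}, that is, acts amenably on a space whose anchor map is proper and onto. Indeed, this property passes to $\HG$ by pulling back the space, and it implies exactness \cite{AD}.

We also use Takai duality \cite{Ab,Ex}. The cross-sectional algebra of a Fell bundle over a group $\Gamma$ is Morita equivalent to $D\rtimes\Gamma$, where $D$ is the smash product. The algebra $D$ is generated as an ideal by hereditary copies of the unit fibre, so it is of type I if the unit fibre is. Suppose the bundle comes from a partial action on a space $W$, and $B$ is a $\Gamma$-algebra. Then $(B\otimes C_0(W))\rtimes\Gamma$ is Morita equivalent to $(B\otimes D)\rtimes\Gamma$, for full and for reduced crossed products.

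\subsection{Homology theories}
A \emph{homology theory} is a functor $\hh$ from separable $C^*$-algebras to graded abelian groups that is homotopy invariant and stable, has natural long exact sequences for all extensions, and commutes with sequential inductive limits. Such a functor factors through $E$-theory \cite{Bl}. The basic example is $K_*$.

\begin{lemma}\label{lem:fibres}
Let $B$ be a separable $C_0(X)$-algebra. If $\hh(B_x)=0$ for all $x\in X$, then $\hh(B)=0$.
\end{lemma}
\begin{proof}
Embed the one-point compactification of $X$ in a cube $[0,1]^k$. By induction on $k$, we may assume $X=[0,1]$. If $a<b<c$, then $\hh(B_b)=0$, so the restriction map
$$\hh(B|_{[a,c]})\to\hh(B|_{[a,b]})\oplus\hh(B|_{[b,c]})$$
is injective. By bisection, a nonzero class stays nonzero on a nested sequence of intervals shrinking to a point $t$. The inductive limit of these restrictions is $B_t$, a contradiction.
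\end{proof}

Let $\Boot$ be the class of separable nuclear $C^*$-algebras that satisfy the UCT. It contains the separable type I algebras. It is closed under Morita equivalence and countable inductive limits, and it has the two-out-of-three property for extensions \cite{Bl}. By \cite{HK} and \cite[Section 9]{MN}, we have:
\begin{enumerate}
\item[(HK)] If an amenable group $Q$ acts on $D$, and $D\rtimes F\in\Boot$ for all finite $F\leq Q$, then $D\rtimes Q\in\Boot$.
\end{enumerate}
By Takai duality, $\Boot$ therefore contains the cross-sectional algebra of every separable Fell bundle over an amenable group whose unit fibre is of type I.

\begin{lemma}\label{lem:detect}
A separable nuclear $C^*$-algebra $B$ lies in $\Boot$ if and only if $\hh(B)=0$ for every homology theory $\hh$ with $\hh(\CC)=0$.
\end{lemma}
\begin{proof}
Necessity holds because $\Boot$ is generated by $\CC$ under the operations above and $KK$-equivalence.

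For sufficiency we use the theorem of Bunke and Duenzinger \cite{BD}. It says that separable $E$-theory embeds fully faithfully in the homotopy category of a compactly assembled presentable stable $\infty$-category $\mathbf E$. The canonical functor $e$ is homotopy invariant and stable, sends extensions to fibre sequences, and preserves sequential inductive limits. A compactly assembled category is a retract of a compactly generated one by colimit-preserving functors \cite[Section 21.1.2]{Lu}. So the colimit-preserving functors $\Psi$ from $\mathbf E$ to spectra detect nonzero objects.

The object $e(\CC)$ is compact. Hence the localization $L$ that kills the localizing subcategory generated by $e(\CC)$ preserves colimits. Each $\pi_*\Psi Le$ is thus a homology theory that vanishes on $\CC$. If all of them vanish on $B$, then $Le(B)=0$. Therefore $B$ is $E$-equivalent to a separable commutative algebra with the same $K$-theory. As $B$ is nuclear, this is a $KK$-equivalence.
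\end{proof}

\section{Amenable orbits}

\begin{definition}\label{def:orbits}
We say that $\G$ has \emph{amenable orbits} if for every compact $K\subseteq\G$ and $\varepsilon>0$ there are a compact $C\subseteq\G$ and a Borel family of probability measures $(\mu_x)_{x\in X}$ such that $\mu_x$ is supported on the finite set $\{x\}\cup s(C\cap\G^x)$ and
$$\|\mu_{r(g)}-\mu_{s(g)}\|_1\leq\varepsilon\qquad\text{for all }g\in K.$$
\end{definition}

This is a groupoid version of the uniform Borel amenability of Elek and Tim\'ar \cite{ET}. It does not restrict the isotropy groups.

\begin{example}\label{ex:orbits}
The following groupoids have amenable orbits.
\begin{enumerate}
\item Amenable groupoids. Push the Reiter functions forward along $s$, and put the missing mass at $x$.
\item Groupoids whose groupoid of germs is amenable, since compact sets of germs lift to compact sets of arrows. This covers bundles of groups, and $\Gamma\ltimes X$ for any group $\Gamma$ acting through the topological full group of an amenable groupoid.
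\item Groupoids whose orbits have uniformly subexponential growth, meaning that $\sup_x|s(K^n\cap\G^x)|$ is subexponential in $n$ for each compact $K$. Let $d_K$ be the graph distance on orbits defined by $K\cup K^{-1}$. Take $\mu_x$ proportional to $\exp(-\delta\, d_K(x,\cdot))$ with $\delta$ small, and truncate at a large radius.
\end{enumerate}
\end{example}

Given a relation on a set, we call a subset \emph{independent} if it contains no related pair.

\begin{lemma}\label{lem:colour}
Let $L$ be a compact metric space of dimension at most $m$. Consider a closed, symmetric, irreflexive relation on $L$ in which each point has at most $k$ neighbours. Then $L$ is covered by $k(m+1)+1$ independent open sets, with no point in more than $m+1$ of them.
\end{lemma}
\begin{proof}
By Hurewicz's theorem \cite{En}, there is a continuous surjection $Z\to L$, with $Z$ compact, metrizable and zero-dimensional, whose fibres have at most $m+1$ points. The pull-back of the relation is closed and irreflexive, with at most $k'=k(m+1)$ neighbours at each point. Partition $Z$ into independent clopen sets $Z_1,\dots,Z_l$.

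Suppose $Z_1\cup\dots\cup Z_{i-1}$ has been partitioned into $k'+1$ independent clopen colour classes. The points of $Z_i$ with no neighbour of a given colour form an open set, and these $k'+1$ open sets cover $Z_i$. A clopen refinement extends the colouring to $Z_i$.

The images in $L$ of the final colour classes are closed and independent, and no point lies in more than $m+1$ of them. By compactness, small open neighbourhoods have the same properties.
\end{proof}

In the next statement it is essential that $N$, $d$ and $\Delta$ do not depend on $n$.

\begin{proposition}\label{prop:data}
Suppose that $\G$ has amenable orbits. Let $K\subseteq\G$ be compact and symmetric, and let $j\geq1$. There are an integer $N\geq2$, an even integer $d$, and a compact symmetric relation $\Delta\subseteq X\times X$ with uniformly finite fibres, with the following property. For every $n\geq1$ there are continuous functions $\xi\colon X\to[0,\infty)^d$ and $\theta\colon X\to[0,1]^d$ such that:
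\begin{enumerate}
\item $\|\xi(x)\|\leq2$ for all $x$, with equality on $s(K)$. At most $N$ coordinates of $\xi(x)$ are nonzero, and $(1-\theta_c)\xi_c=0$ for all $c$.
\item For $g\in K$ and all $c$,
$$\|\xi(r(g))-\xi(s(g))\|\leq 1/j,\qquad|\theta_c(r(g))-\theta_c(s(g))|\log N\leq1/j.$$
\item For each $c$ there is a map $z_c\colon\{\theta_c>0\}\to X$ with $(x,z_c(x))\in\Delta$, such that $\dist(z_c(r(g)),z_c(s(g)))<1/n$ whenever $g\in K$ has both ends in $\{\theta_c>0\}$.
\end{enumerate}
\end{proposition}
\begin{proof}
Take $C$ and $\mu$ as in Definition \ref{def:orbits}, with $\varepsilon=1/(8j^2)$. Choose an open set $C^\circ\supseteq C\cup K\cup s(K)$ contained in a compact set $C'$, and put $L=r(C')\cup s(C')$. Let $\Delta_0$ be the smallest reflexive symmetric relation on $L$ containing $(r,s)(C')$. It is compact, and its fibres have at most $\kappa$ points, for some $\kappa\geq2$. Put $N=\kappa(m+1)$, choose an integer $\ell\geq j\log N$, and let $\Delta=\Delta_0^\ell$ be the $\ell$-fold composite. Choose an even $d>\kappa^{2\ell+1}(m+1)$.

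Fix $n$. Apply Lemma \ref{lem:colour} to the pairs in $\Delta_0^{2\ell+1}$ at distance at least $1/n$. We get an open cover $O_1,\dots,O_d$ of $L$, with no point in more than $m+1$ sets, such that
\begin{equation}\label{eq:sep}
z,z'\in O_c,\quad(z,z')\in\Delta_0^{2\ell+1}\quad\Longrightarrow\quad\dist(z,z')<1/n.
\end{equation}
Define open subsets of $X$ by
$$V_c^0=r(C^\circ\cap s^{-1}(O_c)),\qquad V_c^{i+1}=V_c^i\cup r(C^\circ\cap s^{-1}(V_c^i)).$$
The sets $V_c^0$ cover $s(K)$, and no point lies in more than $N$ of them.

Let $\mathcal P$ be the convex set of tuples $p=(p_c)$ with $p_c\in C_c(V_c^0)_+$ and $\sum p_c\leq1$, with equality on $s(K)$. Put $e_p(x,x')=\sum_c|p_c(x)-p_c(x')|$. We claim that $e_p<2\varepsilon$ on $(r,s)(K)$ for some $p\in\mathcal P$.

Suppose not. Since $e_p$ is convex in $p$, the Hahn--Banach theorem gives a probability measure $\nu$ on $(r,s)(K)$ with $\int e_p\,d\nu\geq2\varepsilon$ for all $p\in\mathcal P$. Choose a Borel partition of $L$ into sets $T_c\subseteq O_c$, and put $b_c(x)=\mu_x(T_c)$ for $x\in s(K)$. Then $b_c$ vanishes off $V^0_c$, $\sum b_c=1$, and $e_b\leq\varepsilon$ on $(r,s)(K)$. Approximate $b_c$ by $f_c\in C_c(V_c^0)_+$, in $L^1$ of both marginals of $\nu$. Put $f=\sum f_c$, and fix $\varphi\in\mathcal P$. The tuple
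$$p_c=f_c/\max(1,f)+\max(0,1-f)\,\varphi_c$$
lies in $\mathcal P$ and is $L^1$-close to $b$. This contradicts the choice of $\nu$, and proves the claim.

For such a $p$, set $\xi_c=2\sqrt{p_c}$. For $g\in K$ we have $\|\xi(r(g))-\xi(s(g))\|^2\leq8\varepsilon=1/j^2$.

Next choose $\theta_c^i\in C_c(V_c^i)$, for $0\leq i<\ell$, with values in $[0,1]$. We require that $\theta_c^0=1$ on $\supp p_c$, and that $\theta^{i+1}_c=1$ on $\supp\theta^i_c\cup r(K\cap s^{-1}(\supp\theta_c^i))$. Let $\theta_c$ be their average. Since $\theta_c^i(s(g))\leq\theta_c^{i+1}(r(g))$ for $g\in K$, and $K$ is symmetric, $\theta_c$ varies by at most $1/\ell$ along $K$. This proves (1) and (2).

If $\theta_c(x)>0$, then $x\in V_c^{\ell-1}$, so we may choose $z_c(x)\in O_c$ with $(x,z_c(x))\in\Delta$. Now (3) follows from \eqref{eq:sep}.
\end{proof}

\section{Subgroupoids with finite orbits}

Fix a $\G$-algebra $A$ and a homology theory $\hh$. In this section and the next we treat three cases at once.
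\begin{enumerate}
\item[(F)] $\rtimes$ is the full crossed product, and $B$ is \emph{null} if $\hh(B)=0$.
\item[(R)] $\G$ is Hausdorff and amenable at infinity, $\rtimes$ is the reduced crossed product, and $B$ is \emph{null} if $\hh(B)=0$.
\item[(Q)] $\rtimes$ is the full crossed product, and $B$ is \emph{null} if $\hh$ vanishes on every quotient of $B$.
\end{enumerate}
In each case, null algebras are closed under Morita equivalence, extensions, and closures of increasing unions of ideals. The sum of two null ideals with null intersection is null. Moreover, a $C_0(X)$-algebra with null fibres is null. This is Lemma \ref{lem:fibres}; in case (Q), note that the fibres of a quotient are quotients of the fibres.

Our hypothesis on the isotropy is the following.
\begin{enumerate}
\item[(I)] For every $x\in X$ and every partial action of $\Gamma_x$ on a space $W$, the algebra $(A_x\otimes C_0(W))\rtimes\Gamma_x$ is null.
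\end{enumerate}

\begin{proposition}\label{prop:finite}
Assume \textup{(I)}. Let $W$ be a $\G$-space, and let $\HG$ be an open subgroupoid of $\G\ltimes W$ such that $\sup_{w\in\HG^{(0)}}|\pi(\HG w)|<\infty$. Then $A\rtimes\HG$ is null.
\end{proposition}
\begin{proof}
The function $w\mapsto|\pi(\HG w)|$ is bounded, invariant and lower semicontinuous. By (C1), it suffices to treat the restriction of $\HG$ to one of its level sets. So assume that it is constant, equal to $k$.

Call an open set $O\subseteq\HG^{(0)}$ \emph{vertical} if both ends of every arrow of $\HG|_O$ have the same image under $\pi$. Every point $w$ has a vertical neighbourhood. To see this, choose bisections $U_1=\HG^{(0)},U_2,\dots,U_k$ of $\HG$ such that the points $\pi(U_iw)$ are defined and distinct, and choose disjoint neighbourhoods $X_i$ of these points. Let $O$ be the set of $w'$ with $\pi(U_iw')\in X_i$ for all $i$. For $w'\in O$, the $k$ points $\pi(U_iw')$ exhaust $\pi(\HG w')$, and only $\pi(w')$ lies in $X_1$. So $O$ is vertical.

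If $O$ is vertical, then $\pi$ makes $A\rtimes\HG|_O$ a $C_0(X)$-algebra. By (C1), its fibre at $x$ is the crossed product of $A_x$ by the restriction of $\HG$ to $O\cap\pi^{-1}(x)$. That restriction is the groupoid of a partial action of $\Gamma_x$. So the fibres are null by (I), and $A\rtimes\HG|_O$ is null. By (C2), so is the ideal $A\rtimes\HG|_{\HG O}$.

An open invariant subset $V$ of $\HG O$ is the saturation of the vertical set $V\cap O$, so its ideal is null too. By induction, finite unions of saturations of vertical sets give null ideals. Countably many vertical sets cover $\HG^{(0)}$, and the result follows.
\end{proof}

\section{The localization theorem}

Assume that $\G$ has amenable orbits. Choose symmetric open sets $K_1\subseteq K_2\subseteq\cdots$ with union $\G$ and with $s(K_j)\subseteq K_j$, each contained in a compact symmetric set. Apply Proposition \ref{prop:data} to that compact set and to $j$. We get $N_j$, $d_j$, $\Delta_j$, and functions $\xi^{j,n}$, $\theta^{j,n}$. We regard $\xi^j$ and $\theta^j$ as bounded continuous functions of $(n,x)\in\NN\times X$.

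\subsection{The limit space}
Let $\G$ act on the second factor of $\NN\times X$. Let $\mathcal E$ be the smallest $\G$-invariant $C^*$-subalgebra of $C_b(\NN\times X)$ that contains $C_0(\NN\times X)$, $C_0(X)$, and the products of $C_0(X)$ with all the $\xi^j_c$ and $\theta^j_c$. It is separable, since $\G$ has a countable basis of bisections.

The spectrum of $\mathcal E$ is a $\G$-space $\overline Y=(\NN\times X)\sqcup Y$ with proper anchor map, and $Y$ is closed and invariant. Each point of $Y$ is the limit of a sequence $(n_\alpha,x_\alpha)$ with $n_\alpha\to\infty$. The functions $\xi^j$ and $\theta^j$ extend continuously to $\overline Y$. Properties (1) and (2) of Proposition \ref{prop:data} are closed conditions, so they hold on $Y$ over the open sets $s(K_j)$ and $K_j$.

\begin{lemma}\label{lem:limit}
If $A\rtimes(\G\ltimes Y)$ is null, then so is $A\rtimes\G$.
\end{lemma}
\begin{proof}
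In cases (F) and (R), put $B=A\rtimes\G$ and $\overline B=A\rtimes(\G\ltimes\overline Y)$. In case (Q), let $B$ be any quotient of $A\rtimes\G$, and let $\overline B$ be the image of $A\rtimes(\G\ltimes\overline Y)$ in $\prod_nB$. In each case $\bigoplus_nB$ is an ideal of $\overline B$, and $\hh$ vanishes on the quotient by (C1) and the hypothesis.

Since the anchor map is proper, there is a homomorphism $\iota\colon B\to\overline B$ with $\mathrm{ev}_n\circ\iota=\mathrm{id}$ for all $n$. If $z\in\hh(B)$, then $\iota_*z$ comes from $\bigoplus_n\hh(B)$. So $z=(\mathrm{ev}_n)_*\iota_*z=0$ for large $n$.
\end{proof}

For $t\in[0,1]$, define $v_{j,t}\colon Y\times\RR^{d_j}\to\RR^{d_j}$ by
$$v_{j,t}(y,q)_c=N_j^{\,t(1-\theta^j_c(y))/2}\,q_c-t\,\xi^j_c(y).$$
We let $\G$ act trivially on $\RR^{d_j}$.

\begin{lemma}\label{lem:estimate}
Let $g\in K_j$ and $\pi(y)=s(g)$. If one of the vectors $v_{j,t}(y,q)$ and $v_{j,t}(gy,q)$ has norm at most $1$, then they differ by at most $4/j$.
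\end{lemma}
\begin{proof}
Write the two vectors as $\lambda q-t\xi$ and $\lambda'q-t\xi'$, with $\lambda,\lambda'$ diagonal and the first vector of norm at most $1$. Then $\|\lambda q\|\leq3$. By Proposition \ref{prop:data}(2), $|\lambda'_c/\lambda_c-1|\leq\exp(1/2j)-1\leq1/j$ and $\|\xi-\xi'\|\leq1/j$.
\end{proof}

Let
$$\Omega_j=\{(y,q):\pi(y)\in s(K_j),\ \|v_{j,1}(y,q)\|<1\}.$$
Let $\HG_j$ be the open subgroupoid of $\G\ltimes(Y\times\RR^{d_j})$ generated by the arrows that lie over $K_j$ and have both ends in $\Omega_j$.

\begin{lemma}\label{lem:narrow}
If $g$ is an arrow of $\G$ that underlies an arrow of $\HG_j$, then $(r(g),s(g))\in\Delta_j^2$. In particular, \textup{(I)} implies that $A\rtimes\HG_j$ is null.
\end{lemma}
\begin{proof}
We drop the index $j$. Write $g=g_k\cdots g_1$ with $g_i\in K$, where $y_i=g_iy_{i-1}$ and $(y_i,q)\in\Omega$ for $0\leq i\leq k$.

The vector $\xi(y_0)$ has norm $2$ and at most $N$ nonzero coordinates. On those coordinates, $v_1(y_0,q)_c=q_c-\xi_c(y_0)$. Hence $|q_c|>N^{-1/2}$ for some $c$. If $\theta_c(y_i)=0$, then $\xi_c(y_i)=0$ and $|v_1(y_i,q)_c|=\sqrt N|q_c|>1$, which is impossible. So $\theta_c(y_i)>0$ for every $i$.

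Choose open bisections $U_i\subseteq K$ containing $g_i$, and write $y_0=\lim(n_\alpha,x_\alpha)$. Put $x_{\alpha,i}=U_i\cdots U_1x_\alpha$, so that $(n_\alpha,x_{\alpha,i})\to y_i$. For large $\alpha$, Proposition \ref{prop:data}(3) gives points $z_{\alpha,i}$ with $(x_{\alpha,i},z_{\alpha,i})\in\Delta$ and $\dist(z_{\alpha,0},z_{\alpha,k})\leq k/n_\alpha$. Along a subsequence, $z_{\alpha,0}$ and $z_{\alpha,k}$ converge to a common point, which is $\Delta$-related to both $s(g)$ and $r(g)$.

The last assertion follows from Proposition \ref{prop:finite}.
\end{proof}

\subsection{The Bott element}
Let $\qq=C_0(-\frac12,\frac12)\rtimes\ZZ/2$, where the generator $\gamma$ acts by reflection. Let $M_j$ be the complex Clifford algebra of $\RR^{d_j}$. It is a matrix algebra, and we write $\gamma$ also for its grading operator. Let $\mathrm{cl}(v)\in M_j$ be Clifford multiplication, so that $\mathrm{cl}(v)$ is odd, self-adjoint and of square $\|v\|^2$. Put $D_j=C_0(\RR^{d_j})\otimes M_j$, and define homomorphisms
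$$F_{j,t}\colon\qq\to C_b(Y,D_j),\qquad F_{j,t}(f\gamma^k)(y,q)=f\bigl(\mathrm{cl}(v_{j,t}(y,q))\bigr)\gamma^k.$$
They depend continuously on $t$. The homomorphism $b_j=F_{j,0}$ takes values in $D_j$. We have $\qq\in\Boot$, $K_0(\qq)=\ZZ$ and $K_1(\qq)=0$, and $b_j$ sends a generator to the Bott class. So $b_j\colon\qq\to D_j$ is a $KK$-equivalence.

Since $\|\mathrm{cl}(v)-\mathrm{cl}(v')\|=\|v-v'\|$ in every dimension, Lemma \ref{lem:estimate} and polynomial approximation show that, for each $u\in\qq$,
\begin{equation}\label{eq:central}
\sup\bigl\{\|F_{j,t}(u)(gy)-F_{j,t}(u)(y)\|:t\in[0,1],\ g\in K_j,\ \pi(y)=s(g)\bigr\}\longrightarrow0
\end{equation}
as $j\to\infty$.

\begin{theorem}\label{thm:main}
Let $\G$ be a second countable \'etale groupoid with finite-dimensional unit space and amenable orbits. Let $A$ be a $\G$-algebra and $\hh$ a homology theory. Let $x$ range over $X$, and let $W$ range over the spaces with a partial action of $\Gamma_x$.
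\begin{enumerate}
\item If $\hh$ vanishes on all the full crossed products $(A_x\otimes C_0(W))\rtimes\Gamma_x$, then it vanishes on the full crossed product $A\rtimes\G$.
\item If $\G$ is Hausdorff and amenable at infinity, the same holds for reduced crossed products.
\item If $\hh$ vanishes on all quotients of the algebras in \textup{(1)}, then it vanishes on all quotients of $A\rtimes\G$.
\end{enumerate}
\end{theorem}
\begin{proof}
These are the cases (F), (R) and (Q), and the hypothesis is (I). Let $B$ be $A\rtimes(\G\ltimes Y)$, or in case (Q) any quotient of it. By Lemma \ref{lem:limit}, it suffices to prove $\hh(B)=0$.

Let $B_j=(A\rtimes\HG_j)\otimes M_j$; in case (Q), let $B_j$ be the image of this algebra in $B\otimes D_j$. There are canonical maps $\rho_j\colon B_j\to B\otimes D_j$, and they are injective in cases (R) and (Q). By Lemma \ref{lem:narrow}, $\hh(B_j)=0$.

The elements $F_{j,t}(u)$ are multipliers of $B\otimes D_j$. By \eqref{eq:central}, they asymptotically commute with every compactly supported section over a bisection, uniformly in $t$. So they asymptotically commute with all of $B$. As $\qq$ is nuclear, the formula $u\otimes a\mapsto(t\mapsto F_{j,t}(u)a)_j$ defines a homomorphism
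$$\Phi'\colon\qq\otimes B\longrightarrow\prod_jC([0,1],B\otimes D_j)\Big/\bigoplus_jC([0,1],B\otimes D_j).$$

Let $a$ be a compactly supported section over a bisection. For large $j$ its support lies over $K_j$. Also, $F_{j,1}(u)$ is supported where $\|v_{j,1}\|\leq1/2$. By Lemma \ref{lem:estimate}, for large $j$ the element $F_{j,1}(u)a$ is therefore a compactly supported section over a bisection of $\HG_j$, and defines an element of $B_j$. These elements give a homomorphism
$$\Phi''\colon\qq\otimes B\to\prod_jB_j\Big/\bigoplus_jB_j$$
that lifts $\Phi'$ at $t=1$. In cases (R) and (Q) this holds because $\rho_j$ is isometric. In case (F) it follows from the universal property of the crossed product: the errors in the relations are sections over single bisections, and their supremum norms tend to zero by \eqref{eq:central}.

Consider the mapping cylinders
$$Z_j=\{(b,\phi)\in B_j\oplus C([0,1],B\otimes D_j):\phi(1)=\rho_j(b)\}.$$
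Then $\hh(Z_j)=\hh(B_j)=0$. Evaluation at $0$ maps $Z_j$ onto $B\otimes D_j$; let $I_j$ be its kernel. The boundary map $\partial_j\colon\hh(B\otimes D_j)\to\hh(I_j)$ is injective.

Together, $\Phi'$ and $\Phi''$ define a homomorphism $\Phi\colon\qq\otimes B\to\prod Z_j/\bigoplus Z_j$ whose value at $t=0$ is $(b_j\otimes\mathrm{id})_j$. Let $P$ be the algebra of pairs $(w,(z_j))$ such that $w\in\qq\otimes B$, the sequence $(z_j)$ represents $\Phi(w)$, and $z_j$ has value $(b_j\otimes\mathrm{id})(w)$ at $0$ for every $j$. Any representative of $\Phi(w)$ can be corrected by a null sequence to meet the last condition. So we have an extension of separable algebras
$$0\to\bigoplus_jI_j\to P\to\qq\otimes B\to0,$$
which maps to each of the extensions $0\to I_j\to Z_j\to B\otimes D_j\to0$.

Let $z\in\hh(\qq\otimes B)$. Its boundary lies in $\bigoplus_j\hh(I_j)$, and by naturality the $j$-th component is $\partial_j(b_j\otimes\mathrm{id})_*z$. This component vanishes for large $j$. Since $\partial_j$ is injective and $b_j$ is a $KK$-equivalence, $z=0$. Finally, $\qq$ is $KK$-equivalent to $\CC$, so $\hh(B)=0$.
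\end{proof}

\begin{remark}
The dimension hypothesis cannot be removed, even for $\G=X$. Dadarlat \cite{Da} constructed a continuous field over the Hilbert cube with nonzero $K$-theory and all fibres isomorphic to $\mathcal O_2$.
\end{remark}

\section{The Baum--Connes conjecture}

\begin{definition}
A groupoid $\G$ has the \emph{full} (respectively \emph{reduced}) \emph{going-down property} if the full (respectively reduced) crossed product $A\rtimes\G$ has zero $K$-theory for every $\G$-algebra $A$ such that $K_*(A_x\rtimes F)=0$ for all $x\in X$ and all finite $F\leq\Gamma_x$.
\end{definition}

For a group, the reduced property is equivalent to the Baum--Connes conjecture with coefficients, and the full property to its analogue for full crossed products \cite{MN}. Both hold for a-T-menable groups \cite{HK}, and the reduced one holds for hyperbolic groups \cite{La}.

For a Hausdorff \'etale groupoid, the reduced property implies the conjecture with coefficients. Indeed, by \cite{BP} the assembly map for $A$ is an isomorphism if and only if $K_*(N(A)\rtimes_r\G)=0$, where $N(A)$ is a weakly contractible $\G$-algebra. The fibres of $N(A)$ are $KK^F$-contractible for all finite subgroups $F$ of the isotropy groups.

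\begin{theorem}\label{thm:BC}
Let $\G$ be a second countable \'etale groupoid with finite-dimensional unit space and amenable orbits.
\begin{enumerate}
\item $\G$ has the full going-down property if and only if all its isotropy groups have it.
\item Suppose $\G$ is Hausdorff and amenable at infinity. Then $\G$ has the reduced going-down property if and only if all its isotropy groups satisfy the Baum--Connes conjecture with coefficients. In that case $\G$ satisfies the Baum--Connes conjecture with coefficients.
\end{enumerate}
\end{theorem}
\begin{proof}
We treat both parts together. Suppose that the isotropy groups have the property, and that $K_*(A_x\rtimes F)=0$ for all $x$ and all finite $F\leq\Gamma_x$. Consider a partial action of $\Gamma_x$ on $W$. By Takai duality, $(A_x\otimes C_0(W))\rtimes\Gamma_x$ is Morita equivalent to $(A_x\otimes D)\rtimes\Gamma_x$, for a separable type I algebra $D$ with a global action.

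Let $F\leq\Gamma_x$ be finite. By \cite{MNa}, every separable type I $F$-algebra lies in the localizing subcategory of $KK^F$ generated by the algebras $C(F/F')$ with $F'\leq F$ cyclic. The functor $K_*((A_x\otimes-)\rtimes F)$ vanishes on these generators, hence on $D$. The property for $\Gamma_x$ now gives $K_*((A_x\otimes D)\rtimes\Gamma_x)=0$. By Theorem \ref{thm:main}, $K_*(A\rtimes\G)=0$.

Conversely, let $B$ be a $\Gamma_x$-algebra. Transport it along the orbit of $x$, and let $A$ be the $c_0$-sum of the resulting fibres. This is a $\G$-algebra whose fibres off the orbit are zero, and $A\rtimes\G$ is Morita equivalent to $B\rtimes\Gamma_x$. So the property passes from $\G$ to $\Gamma_x$.
\end{proof}

The exactness hypothesis in (2) cannot be omitted. The counterexamples of Higson, Lafforgue and Skandalis \cite{HLS} include bundles of finite and free groups. Together with Example \ref{ex:orbits}, the theorem gives the following.

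\begin{corollary}
Let $\Gamma$ be an exact group acting on a finite-dimensional space $X$ with amenable orbits, for instance orbits of uniformly subexponential growth. If every stabilizer satisfies the Baum--Connes conjecture with coefficients, then so does $\Gamma\ltimes X$.
\end{corollary}

\begin{corollary}
Consider a foliation of a compact manifold whose leaves have uniformly subexponential growth and a-T-menable holonomy groups. Its holonomy groupoid on a complete transversal, Hausdorff or not, has the full going-down property.
\end{corollary}

\section{The UCT for quotients}

To apply Theorem \ref{thm:main}(3), we need to understand quotients of crossed products by the isotropy groups. Let $H$ be a virtually polycyclic group, and let $F$ be its largest normal virtually nilpotent subgroup. Then $F$ is characteristic, and $H/F$ is virtually abelian by Mal'cev's theorem. Let $\omega$ be a $2$-cocycle on $H$, and let $U_h$ be the canonical unitaries of $C^*(H,\omega)$. Call $f\in F$ \emph{regular} if its $F$-conjugacy class is finite and $U_f$ commutes with $U_{f'}$ whenever $f'\in F$ commutes with $f$.

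\begin{lemma}\label{lem:simple}
If no element of $F\setminus\{1\}$ is regular, then $C^*(H,\omega)$ is simple.
\end{lemma}
\begin{proof}
The hypothesis is Kleppner's condition for $(F,\omega)$. By \cite{BO}, it implies simplicity for FC-hypercentral groups, so $C^*(F,\omega)$ is simple.

The elements of $H$ with finite $F$-conjugacy class form a normal subgroup $C$. It is finitely generated, so it centralizes a subgroup $F_0$ of finite index in $F$. Then $C\cap F_0$ is central in $C$. The quotient $C/(C\cap F_0)$ is finitely generated and finite-by-(virtually abelian), hence virtually abelian. Thus $C$ is virtually nilpotent, and $C\leq F$.

Let $h\in H\setminus F$, and suppose that $U_h$ acts on $C^*(F,\omega)$ as a unitary $w\in C^*(F,\omega)$ does. Then $w^*U_h$ commutes with every $U_f$. Its Fourier coefficients are supported on $Fh$, and their moduli are constant on $F$-conjugacy classes. These classes are infinite, so $w^*U_h=0$, which is absurd. Thus $H/F$ acts by outer automorphisms, and the twisted crossed product $C^*(H,\omega)$ is simple by \cite{Be}.
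\end{proof}

\begin{proposition}\label{prop:poly}
Let $(B_\gamma)_{\gamma\in\Gamma}$ be a separable Fell bundle over a locally virtually polycyclic group, with $B_1$ of type I. Then every quotient $B$ of its cross-sectional algebra lies in $\Boot$.
\end{proposition}
\begin{proof}
By passing to inductive limits, we may assume that $\Gamma$ is virtually polycyclic. Its subgroups then satisfy the ascending chain condition. We induct on the pair formed by the Hirsch length of $\Gamma$ and the largest order of a finite subgroup, ordered lexicographically. This pair does not increase on passing to a subgroup, and it decreases on dividing by a nontrivial normal subgroup.

It suffices to show that every nonzero quotient $B$ has a nonzero hereditary subalgebra in $\Boot$. Indeed, that subalgebra generates an ideal in $\Boot$, and transfinite iteration gives a countable composition series with subquotients in $\Boot$.

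Replace the bundle by its image in $B$. As $B_1$ is of type I, it has a nonzero commutative hereditary subalgebra $C_0(W)$. Replace $B$ and each $B_\gamma$ by their compressions by $C_0(W)$. In the same way, we may shrink $W$ to any nonempty open subset. Now $\Gamma$ acts partially on $W$, and $B_\gamma$ is the space of sections of a line bundle over the domain of $\gamma$.

Choose a subgroup $H$ maximal among those that fix a nonempty open set pointwise, and shrink $W$ so that $H$ fixes $W$. For $\gamma\notin H$, the fixed set of $\gamma$ is locally closed with empty interior. By Baire's theorem, a generic point has stabilizer $H$. If $B_\gamma\neq0$, then $H$ and $\gamma^{-1}H\gamma$ both fix the domain of $\gamma$. By maximality, applied also to $\gamma^{-1}$, the element $\gamma$ normalizes $H$.

Let $F\leq H$ be as above. The fibres over $w\in W$ define a $2$-cocycle $\omega_w$ on $H$, and the set of $w$ at which a given $f\in F$ is regular is closed. Choose $R\leq F$ maximal among the subgroups generated by finitely many elements that are all regular on one nonempty open set. Shrink $W$ to that set. Conjugation by the fibres of $B_\gamma$ preserves regularity, so as before every $\gamma$ with $B_\gamma\neq0$ normalizes $R$. Replacing $\Gamma$ by a subgroup, we may assume that $R$ is normal.

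Suppose $R\neq1$. The generators of $R$ have finite conjugacy classes in $F$, so the centre $R_0$ of $R$ has finite index in $R$. By regularity, $R_0$ is central in each $C^*(R,\omega_w)$. Hence the algebra $B_R$ generated by the $B_\gamma$ with $\gamma\in R$ is subhomogeneous. Now $B$ is a quotient of the cross-sectional algebra of a Fell bundle over $\Gamma/R$ with unit fibre $B_R$, and the induction hypothesis applies.

Suppose $R=1$. Then each $f\neq1$ is regular only on a nowhere dense set. By Lemma \ref{lem:simple}, a generic point $w$ has stabilizer $H$ and a simple algebra $C^*(H,\omega_w)$. Let $p\neq0$ be the indicator function of $w$, viewed in $C_0(W)^{**}\subseteq B^{**}$. Let $a=\sum a_\gamma$ be a finite sum with $a_\gamma\in B_\gamma$. Then $pa_\gamma p=0$ for $\gamma\notin H$. The compressions $pB_hp$, for $h\in H$, form a nonzero representation of $C^*(H,\omega_w)$, which must be faithful. Using the canonical trace, we obtain
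$$\|a\|_B\geq\|pap\|=\Bigl\|\sum_{h\in H}a_h(w)\Bigr\|_{C^*(H,\omega_w)}\geq|a_1(w)|.$$
Such points $w$ are dense, so $\|a_1\|\leq\|a\|_B$. Thus $B$ is topologically graded. Since $\Gamma$ is amenable, $B$ is the cross-sectional algebra itself \cite{Ex}, and it lies in $\Boot$ by (HK).
\end{proof}

By \cite{BGHL}, the groupoid $\G$ is amenable if and only if $C^*_r(\G)$ is nuclear, and then $C^*(\G)=C_r^*(\G)$.

\begin{theorem}\label{thm:UCT}
Let $\G$ be an amenable second countable \'etale groupoid with finite-dimensional unit space and locally virtually polycyclic isotropy groups. Then every ideal and every quotient of $C^*(\G)$ satisfies the UCT.
\end{theorem}
\begin{proof}
Let $\hh$ be a homology theory with $\hh(\CC)=0$. By Proposition \ref{prop:poly} and Lemma \ref{lem:detect}, the hypothesis of Theorem \ref{thm:main}(3) holds for $A=C_0(X)$. So $\hh$ vanishes on all quotients of $C^*(\G)$. These are nuclear, hence lie in $\Boot$ by Lemma \ref{lem:detect}. For ideals, use the two-out-of-three property.
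\end{proof}

When $X$ is a point, this says that every unitary representation of a locally virtually polycyclic group generates an algebra in $\Boot$, which extends \cite{EG}.

The \emph{singular ideal} $J$ of $C^*_r(\G)$ consists of the elements that, as functions on $\G$, vanish outside a meagre set. The \emph{essential algebra} is $C^*_{\mathrm{ess}}(\G)=C^*_r(\G)/J$ \cite{KM}.

\begin{theorem}\label{thm:ess}
Let $\G$ be an amenable second countable \'etale groupoid with finite-dimensional unit space. Let $c\colon\G\to Q$ be a continuous cocycle into an amenable group, and suppose that the isotropy groups of $c^{-1}(1)$ are locally virtually polycyclic. Then $C^*_{\mathrm{ess}}(\G)$ satisfies the UCT. So does the quotient of $C^*(\G)$ by any $Q$-graded ideal.
\end{theorem}
\begin{proof}
The ideal $J$ is stable under restriction to the clopen sets $c^{-1}(t)$. As $Q$ is amenable, $J$ is graded. The quotient by a graded ideal is the cross-sectional algebra of a Fell bundle over $Q$. So it is Morita equivalent to $D\rtimes Q$, where $D$ is an equivariant quotient of the algebra of the skew product $\G\times_cQ$.

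Let $F\leq Q$ be finite. Then $D\rtimes F$ is Morita equivalent to a quotient of $C^*(\G\ltimes(X\times Q/F))$. This groupoid is amenable, and its unit space is finite-dimensional. Each of its isotropy groups contains an isotropy group of $c^{-1}(1)$ with finite index, so it is locally virtually polycyclic. By Theorem \ref{thm:UCT}, $D\rtimes F\in\Boot$. Now apply (HK).
\end{proof}

\begin{remark}\label{rem:open}
We do not know whether Theorem \ref{thm:UCT} holds for arbitrary amenable isotropy groups. By Theorem \ref{thm:main}(3), it would follow from the UCT for all quotients of $C_0(W)\rtimes\Gamma$, for partial actions of amenable groups $\Gamma$.
\end{remark}

\section{Zappa--Sz\'ep products}

We use the terminology of \cite[Sections 7 and 8]{OP}. Let $\Gamma$ be a submonoid of an amenable group $Q$ with $\Gamma\cap\Gamma^{-1}=\{1\}$. Let $\Lambda$ be a countable finitely aligned $\Gamma$-graph, and let $(\Lambda,G,\varphi)$ be a category system that preserves degrees. We do not assume that the system is pseudo free. Let $\G$ be the tight groupoid of $\Lambda\rtimes^\varphi G$. Its unit space is zero-dimensional, and the degree induces a continuous cocycle $\overline{\mathbf d}\colon\G\to Q$.

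\begin{corollary}
If $G$ is locally virtually polycyclic and $C^*_r(\G)$ is nuclear, then $C^*_{\mathrm{ess}}(\G)$ satisfies the UCT.
\end{corollary}
\begin{proof}
A filter contains at most one path of each degree. So an isotropy element of degree $1$ at a filter $\eta$ is the germ of $\tau^{(\beta,g)}\sigma^{(\beta,1)}$, where $\beta\in\eta$ and $g$ fixes the tail of $\eta$ after $\beta$. As $\eta$ is directed, finitely many such elements can be written with the same $\beta$. They then lie in a homomorphic image of a subgroup of $G$. Hence Theorem \ref{thm:ess} applies to $\overline{\mathbf d}$.
\end{proof}

Now let $\Lambda$ be the free monoid on a finite alphabet $\mathsf X$ with at least two letters. Then $G$ acts self-similarly, with sections $g|_u$, and the unit space of $\G$ is $\mathsf X^{\NN}$.

\begin{corollary}
If the action of $G$ is faithful and contracting, then $C^*_{\mathrm{ess}}(\G)$ is a Kirchberg algebra that satisfies the UCT. It is therefore determined by its $K$-theory together with the class of the unit.
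\end{corollary}
\begin{proof}
The groupoid is amenable \cite{Ne,MS}. It is minimal, topologically free and locally contracting, so its essential algebra is simple and purely infinite \cite{KM}. Any finite set of isotropy elements of degree zero at a point is represented by elements of the nucleus after one sufficiently long prefix. So the isotropy groups of the kernel of $\overline{\mathbf d}$ are finite. Apply Theorem \ref{thm:ess} and the Kirchberg--Phillips theorem.
\end{proof}

The last application allows $G$ and the isotropy groups to be non-amenable, and the action to be non-faithful.

\begin{corollary}
Suppose that $G\ltimes\mathsf X^{\NN}$ has amenable orbits, for instance orbits of uniformly subexponential growth. Then $\G$ has the full going-down property if and only if its isotropy groups have it.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:BC}, it suffices to show that $\G$ has amenable orbits. A compact subset of $\G$ is covered by finitely many bisections $\beta w\mapsto\alpha g(w)$, with $|\alpha|,|\beta|\leq M$. Fix $n>M$. Let $(\nu_w)$ be as in Definition \ref{def:orbits} for $G\ltimes\mathsf X^\NN$, with variation at most $\varepsilon$ under the finitely many sections $g|_u$ with $|u|\leq n$. Let $\sigma$ be the shift, and put $\mu_x=\frac1n\sum_{i<n}\nu_{\sigma^ix}$.

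If $x=\beta w$ and $x'=\alpha g(w)$, then $\sigma^{|\alpha|+i}x'=g|_{w_1\cdots w_i}(\sigma^{|\beta|+i}x)$. Hence $\|\mu_x-\mu_{x'}\|_1\leq\varepsilon+2M/n$. The measures $\mu_x$ satisfy the support condition, since only finitely many shifts and group elements are involved.
\end{proof}

\end{document}
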